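\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{sublemma}{}[theorem]
\numberwithin{equation}{section}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Comatroids and the Geometric Ramsey Theorem]{A triple-exponential bound for the Geometric Ramsey Theorem over every finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Graham, Leeb, and Rothschild proved that every $r$-coloring of the points of a sufficiently large projective geometry over $GF(q)$ has a monochromatic flat of rank $t$. The published bounds on the rank that is needed are, at best, towers whose height grows with $t$. We prove, for every prime power $q$, a bound that is triply exponential in a polynomial in $q$, $r$, and $t$. We also show that a large $2$-colored projective geometry either contains all small colorings or has a large flat whose color classes are comatroids, that is, are built from the empty set by direct sums and complements.
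\end{abstract}

\maketitle

\section{Introduction}

For matroid terminology, we refer to \cite{ox}. Throughout, $q$ is an arbitrary prime power, and a \textbf{projective flat} is a flat of $PG(n-1,q)$. Oxley and Singh \cite{os} introduced a matroid analogue of cographs. We use their definition for sets of points in a projective geometry, where it makes sense over every finite field. A \textbf{comatroid} is a set obtained by the following rules:

\begin{enumerate}[label=(\roman*)]
\item the empty set is a comatroid;
\item the union of two comatroids with disjoint spans is a comatroid; and
\item if a projective flat $F$ contains a comatroid $X$, then $F-X$ is a comatroid.
\end{enumerate}

Erd\H{o}s and Hajnal \cite{eh} found large cliques or stable sets in graphs by first finding large induced cographs. Our aim is to bound the Ramsey numbers of projective geometries; for two colors, comatroids play a similar role. Let $R_q(t;r)$ be the least $n$ such that every $r$-coloring of the points of $PG(n-1,q)$ has a monochromatic projective flat of rank $t$. Let $R_q(s,t)$ be the least $n$ such that every coloring of these points green and red has a green projective flat of rank $s$ or a red one of rank $t$. These numbers exist by a theorem of Graham, Leeb, and Rothschild \cite{glr}.

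Their size is poorly understood. The proofs for general $q$ \cite{glr,spencer} apply the Hales--Jewett Theorem repeatedly, and so give enormous bounds even when combined with the work of Shelah \cite{shelah}. Taylor \cite{taylor} bounded $R_2(t;r)$ by a tower of height $2r(t-1)$. Frederickson and Yepremyan \cite{fy} obtained height $(r-1)(t-1)+1$ for $q$ in $\{2,3\}$. Recently, Bishnoi and Kucheriya \cite{bk} removed the dependence of the height on $r$ when $q=2$. In all of these bounds, the height grows with $t$. By contrast, the probabilistic lower bound on $R_2(t;2)$ has order only $2^t/t$ (see \cite{fy}). Off the diagonal, Hunter and Pohoata \cite{hp} proved that $R_2(2,t)=O(t^7)$.

Our main result is that three exponentials suffice, whatever the field, the rank, and the number of colors.

\begin{theorem}
\label{main}
There is an absolute constant $C$ such that, for all prime powers $q$ and all $r,t\ge 2$,
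\[R_q(t;r)\le 2^{2^{2^{Cqr^2t^2}}}.\]
\end{theorem}

For two colors, we obtain more information and a better bound.

\begin{theorem}
\label{dichotomy}
There is an absolute constant $C$ with the following property. Let $s,t\ge 2$, let $\log_2\log_2 n\ge 2^{Cqs}t$, and color the points of $PG(n-1,q)$ green and red. Then
\begin{enumerate}[label=(\roman*)]
\item the green points of some rank-$t$ projective flat form a comatroid; or
\item every green-red coloring of $PG(s-1,q)$ occurs on some rank-$s$ projective flat.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{twocolors}
There is an absolute constant $C$ such that, for all prime powers $q$ and all $t\ge s\ge 2$,
\[R_q(s,t)\le 2^{2^{2^{Cqs}t}}.\]
\end{corollary}

These results do not determine the true order of growth, which may be singly exponential in $t$. Nor do they treat colorings of flats of rank exceeding one.

From \cite{os}, we take the definition above; no theorem from that paper is needed. Comatroids enter through chains of flats whose successive differences are monochromatic. Such chains are the classical route to the Geometric Ramsey Theorem, and are the targets of \cite{mo}. In the earlier proofs, each link of the chain costs at least one exponential. We make each link cost only a power. To do this, we show that the dual functions of Gowers norms are nearly constant on affine flats of polynomial dimension (Theorem~\ref{local}). The proof splits a flat into a direct sum of lines that do not interact, and then applies the Sunflower Lemma. It uses no density theorem for lines, which is why it works over every field.

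The model for Theorem~\ref{local} is Gowers's local inverse theorem for the integers \cite{gowers}. Global inverse theorems with strong bounds are known for $U^k$ in characteristic at least $k$ \cite{mil}, and for $U^4$ in every characteristic \cite{gp}. We need all orders in a fixed characteristic, with explicit dependence on the order. Several of our tools have antecedents. Dual functions are described through kernels of lower order in \cite{tao} and \cite{cgs}, and our random sampling is in the spirit of Croot and Sisask \cite{cs}. The permutation of letters among matched blocks recalls K\v{r}\'i\v{z} \cite{kriz}, and the second-moment argument that follows it recalls \cite{polymath}. Lemma~\ref{model} is a dense model theorem (see \cite{gowers2}). Density increments on nested sets were used for coloring problems by Sanders \cite{sanders}.

Section~\ref{prelim} contains preliminary results and the statement of Theorem~\ref{local}. That theorem is proved in Sections~\ref{ordered} and \ref{direct}. The results stated above are deduced from it in Section~\ref{mono}.

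\section{Preliminaries}
\label{prelim}

We identify a set of projective points with the set of non-zero vectors that represent them. From now on, an unqualified \textbf{flat} is a coset of a subspace, and a \textbf{line} is a flat of dimension one. We begin with the property of comatroids that links them to Ramsey numbers.

\begin{lemma}
\label{perfect}
Let $X$ be a comatroid contained in a projective flat $F$. Then $X$ and $F-X$ contain projective flats whose ranks sum to $r(F)$.
\end{lemma}

\begin{proof}
The conclusion does not depend on the choice of $F$. Indeed, on passing from the span of $X$ to $F$, we can extend the second flat by a complement of that span; in the other direction, we intersect the second flat with the span. Hence the conclusion holds for the empty set and is preserved by rule (iii).

For rule (ii), let the span of $X_i$ be $U_i\oplus W_i$ for $i$ in $\{1,2\}$, where $U_i-\{0\}\subseteq X_i$ and $W_i$ avoids $X_i$. We may assume there is a linear injection $\iota\colon U_2\to U_1$. Then $W_1\oplus W_2\oplus\{u+\iota(u):u\in U_2\}$ avoids $X_1\cup X_2$ and is complementary to $U_1$.
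\end{proof}

Let $V$ be a finite vector space over $GF(q)$. All averages are uniform, and the norm of an operator is its operator norm. A \textbf{feature map} is a map $\phi$ from $V$ to the unit ball of a finite-dimensional real inner-product space $H$. Its \textbf{kernel} is $C(a,b)=\ip{\phi(a)}{\phi(b)}$. Its \textbf{covariance} is the positive semidefinite operator $\Sigma$ given by $\Sigma v=\E_b\ip{v}{\phi(b)}\phi(b)$, which has trace at most one. We write
\[|v|_\Sigma=\ip{v}{\Sigma v}^{1/2},\qquad \rho(a)=\Sigma^{1/2}\phi(a),\qquad \delta(a,a')=\|\rho(a)-\rho(a')\|.\]
Thus $\delta$ is a pseudometric on $V$. The map $\rho$ is itself a feature map, with covariance $\Sigma^2$. We denote the pseudometric that it defines in the same way by $\delta^*$.

For $p$ in $V$ and a tuple $Y=(y_1,\dots,y_M)$ of elements of $V$, define $\Phi_p\colon\mathbb{R}^M\to H$ by $\Phi_p\xi=M^{-1/2}\sum_i\xi_i\phi(p+y_i)$. Then $\|\Phi_p\|\le1$. We say that $Y$ is \textbf{$\theta$-good at $p$} if $\|\Phi_p\Phi_p^*-\Sigma\|\le\theta^2$.

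\begin{lemma}
\label{basic}
Let $\phi$ be a feature map.
\begin{enumerate}[label=(\roman*)]
\item $\delta^*\le\delta$ and $\delta^3\le4\delta^*$.
\item For $0<\varepsilon\le 1$, there is a partition of $V$ into at most $(9/\varepsilon)^{16/\varepsilon^2}$ sets of $\delta$-diameter at most $\varepsilon$.
\item Let $b\ge4$ and $p\in V$. A uniformly random tuple of length $b^{15}$ fails to be $b^{-3}$-good at $p$ with probability at most $\exp(-b^3/8)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v=\phi(a)-\phi(a')$. Then $\delta(a,a')^2=\ip{v}{\Sigma v}$ and $\delta^*(a,a')^2=\ip{v}{\Sigma^3v}$. As $\|\Sigma\|\le1$ and $\|v\|\le2$, part (i) follows from H\"older's inequality.

At most $16/\varepsilon^2$ eigenvalues of $\Sigma$ are at least $\varepsilon^2/16$, and each $\rho(a)$ is within $\varepsilon/4$ of its projection onto the span of the corresponding eigenvectors. The unit ball of $\mathbb{R}^N$ is covered by $(1+8/\varepsilon)^N$ balls of radius $\varepsilon/4$. Thus (ii) holds.

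For (iii), let $M=b^{15}$. The operator $\Phi_p\Phi_p^*$ is an average of $M$ independent operators, each with mean $\Sigma$ and Hilbert--Schmidt norm at most one. Its Hilbert--Schmidt distance from $\Sigma$ has mean at most $M^{-1/2}\le b^{-6}/2$. Altering one entry of the tuple changes this distance by at most $2/M$. By the bounded differences inequality \cite{mcd}, the distance exceeds its mean by $b^{-6}/2$ with probability at most $\exp(-b^{-12}M/8)$.
\end{proof}

The next lemma recovers the distance between the ends of a path from kernel values along the path. It is important that the error is only linear in the length of the path.

\begin{lemma}
\label{path}
Let $\phi$ be a feature map, let $0<\theta\le\frac12$, and let $0\in Y_0\subseteq V$. Suppose that a tuple $Y$ is $\theta$-good at each of $p_0,\dots,p_m$ and $p'_0,\dots,p'_m$, and that
\[|C(p_i+y,p_j+y')-C(p'_i+y,p'_j+y')|\le\theta^2\]
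whenever $|i-j|\le1$ and $y,y'\in Y\cup Y_0$. Then, for all $y,y'$ in $Y_0$,
\[|\ip{\rho(p_0+y)}{\rho(p_m+y')}-\ip{\rho(p'_0+y)}{\rho(p'_m+y')}|\le10(m+1)\theta.\]
Moreover, $|\delta(p_0,p_m)^2-\delta(p'_0,p'_m)^2|\le40(m+1)\theta$.
\end{lemma}

\begin{proof}
Write $\Phi_i$ for $\Phi_{p_i}$, and let $\Phi_{-1}\colon\mathbb{R}\to H$ send $1$ to $\phi(p_0+y)$. Define $\Psi_i$ in the same way from the second path. An $M\times M'$ matrix whose entries have size at most $\theta^2/\sqrt{MM'}$ has norm at most $\theta^2$. Hence
\begin{equation}
\label{gram}
\|\Phi_i^*\Phi_j-\Psi_i^*\Psi_j\|\le\theta^2\quad\text{when }|i-j|\le1.
\end{equation}
Let $\xi_{-1}=1$ and, for $0\le i\le m$, let
\[\xi_i=(\Phi_i^*\Phi_i+\theta^2I)^{-1}\Phi_i^*\Phi_{i-1}\xi_{i-1}.\]
Put $v_i=\Phi_i\xi_i$ and $v'_i=\Psi_i\xi_i$. By induction and the singular value decomposition of $\Phi_i$, we have $\|v_i\|\le1$ and $\|\xi_i\|\le1/(2\theta)$. Also $\Phi_i^*(v_{i-1}-v_i)=\theta^2\xi_i$, and this has norm at most $\theta/2$. By (\ref{gram}), it follows that $\|v'_i\|^2\le5/4$ and $\|\Psi_i^*(v'_{i-1}-v'_i)\|\le3\theta/2$. Since $Y$ is good at $p'_i$,
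\[|v'_{i-1}-v'_i|_\Sigma^2\le\tfrac94\theta^2+5\theta^2\le9\theta^2.\]
The same bound holds for $|v_{i-1}-v_i|_\Sigma^2$.

Let $u=\phi(p_m+y')$ and $u'=\phi(p'_m+y')$. Then $\ip{\rho(p_0+y)}{\rho(p_m+y')}=\ip{v_{-1}}{\Sigma u}$. This is within $3(m+1)\theta$ of $\ip{v_m}{\Sigma u}$, which is within $2\theta^2$ of $\ip{\Phi_m^*v_m}{\Phi_m^*u}$. The corresponding statements hold for the second path. Finally, $\|\Phi_m^*v_m-\Psi_m^*v'_m\|\le\theta/2$ and $\|\Phi_m^*u-\Psi_m^*u'\|\le\theta^2$. The total error is at most $6(m+1)\theta+\theta/2+5\theta^2$, so the first assertion holds. For the second, expand $\delta^2$ and apply the first assertion to the whole paths and to their ends.
\end{proof}

A \textbf{signal} is a function $f\colon V\to[-1,1]$. For $k\ge0$, its \textbf{dual function of order $k$} is
\[D_kf(a)=\E_{x\in V^{k+1}}\prod_{\omega\in\{0,1\}^{k+1}-\{0\}}f(a+\omega\cdot x).\]
Thus $D_0f$ is constant. The \textbf{Gowers norm} is given by $\|f\|_{U^{k+1}}^{2^{k+1}}=\E_af(a)D_kf(a)$, and it satisfies $|\E f|\le\|f\|_{U^{k+1}}$. For $k\ge1$, the \textbf{order-$k$ feature map} of $f$ sends $a$ to the element
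\[x\mapsto\prod_{\omega\in\{0,1\}^k-\{0\}}f(a+\omega\cdot x)\]
of $L^2(V^k)$. For this map, $D_kf(a)=\E_bC(a,b)f(b)$. Hence, by the Cauchy--Schwarz inequality,
\begin{equation}
\label{lip}
|D_kf(a)-D_kf(a')|\le\delta(a,a').
\end{equation}
Directly from the definitions, for all $h,h',z$ in $V$,
\begin{equation}
\label{lower}
C(z+h,z+h')=D_{k-1}f'(z),\quad\text{where }f'(a)=f(a+h)f(a+h').
\end{equation}
Translating $f$ translates $\phi$, $\rho$, $\delta$, and $D_kf$, and it leaves $\Sigma$ unchanged.

Define integers by $\tau_1=40$, $c_k=1250\tau_k^2$, and $\tau_{k+1}=400c_k\tau_k$. Since $10^3\tau_{k+1}\le(10^3\tau_k)^3$, we have
\begin{equation}
\label{ck}
c_k\le2^{11\cdot3^k}.
\end{equation}
We call an integer $P$ \textbf{large} if $P\ge\max\{q,K\}$, where $K$ is an absolute constant big enough for the numerical inequalities in Sections~\ref{ordered} and \ref{direct}.

\begin{theorem}
\label{local}
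Let $k\ge1$, let $P$ be large, and let $\delta_1,\dots,\delta_P$ be the pseudometrics of the order-$k$ feature maps of $P$ signals on $V$. Let $\Lambda$ be a flat in $V$ of dimension at least $P^{c_k}$. Then all but a $1/P$ fraction of $\Lambda$ can be partitioned into $P$-dimensional flats, each of which has $\delta_i$-diameter at most $1/P$ for all $i$.
\end{theorem}

We end the section with a case of the generalized von Neumann inequality (see \cite{gt}). Let $\Pi_s$ be the set of vectors in $GF(q)^s$ whose first non-zero entry is $1$. These represent the points of $PG(s-1,q)$.

\begin{lemma}
\label{count}
Let $s\ge2$ and $d=(q-1)(s-1)$. For each $\pi$ in $\Pi_s$, let $f_\pi$ and $g_\pi$ map $V$ to $[0,1]$, and suppose that $\|f_\pi-g_\pi\|_{U^{d+1}}\le\zeta$. Then
\[\Big|\E_{x\in V^s}\prod_\pi f_\pi(\pi\cdot x)-\E_{x\in V^s}\prod_\pi g_\pi(\pi\cdot x)\Big|\le|\Pi_s|\,\zeta.\]
\end{lemma}

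\begin{proof}
By changing one factor at a time, it suffices to show that $|\E_x\prod_\pi u_\pi(\pi\cdot x)|\le\|u_{\pi_0}\|_{U^{d+1}}$ for all signals $u_\pi$ and all $\pi_0$. Choose coordinates $v_1,\dots,v_s$ on $GF(q)^s$ in which $\pi_0=(1,0,\dots,0)$. Let $\lambda_0,\dots,\lambda_d$ be the linear forms $v_1$ and $v_1-cv_i$, for $i\ge2$ and $c\neq0$. Each is $1$ at $\pi_0$, and each other point is a zero of one of them. For fixed $w_0,\dots,w_d$ in $V$, a translation of $x$ replaces every $\pi\cdot x$ by $\pi\cdot x+\sum_j\lambda_j(\pi)w_j$. Now fix $x$ and average over the $w_j$. The factor for $\pi_0$ is $u_{\pi_0}(\pi_0\cdot x+\sum_jw_j)$, and each other factor is independent of some $w_j$. Applying the Cauchy--Schwarz inequality once for each $w_j$ gives the result.
\end{proof}

\section{Ordered sums of lines}
\label{ordered}

We prove Theorem~\ref{local} by induction on the order. In this section, we use the lower orders to find sums of lines in which the later lines have no effect on distances along the earlier ones.

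\begin{proposition}
\label{split}
Let $d\ge1$, and assume that Theorem~\ref{local} holds for all $k<d$. Let $P$ be large, let $f_1,\dots,f_P$ be signals, and let $\rho_1,\dots,\rho_P$ come from their order-$d$ feature maps. Let $0\in Y_0\subseteq V$ with $|Y_0|\le P$. Let $\Lambda$ be a flat of dimension $n\ge P^{\tau_d}$, with an ordered basis for its direction space. Then all but a $1/P$ fraction of $\Lambda$ can be partitioned into flats $\Gamma$, each of whose direction spaces has a basis $v_1,\dots,v_P$ such that
\begin{enumerate}[label=(\roman*)]
\item the support of $v_j$ lies entirely before that of $v_{j+1}$ for all $j<P$; and
\item if $1\le j\le P$, if $u,u'\in\Gamma$ with $u-u'\in{\rm span}(v_1,\dots,v_j)$, and if $h\in{\rm span}(v_{j+1},\dots,v_P)$, then, for all $i$ and all $y,y'$ in $Y_0$,
\[|\ip{\rho_i(u+y)}{\rho_i(u'+y')}-\ip{\rho_i(u+h+y)}{\rho_i(u'+h+y')}|\le1/P.\]
\end{enumerate}
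\end{proposition}

\begin{proof}
By translating the signals, we may assume that $\Lambda$ is a subspace, which we identify with $GF(q)^n$. For $a$ in $\Lambda$, let $a_{>p}$ be obtained by setting the first $p$ coordinates of $a$ to zero. Let $P_d=b_d=P$ and define, working downwards,
\[P_{k-1}=b_k^{40}\quad(1\le k\le d),\qquad b_k=P_k^{7c_k+3}\quad(1\le k<d).\]
Put $\theta_k=b_k^{-3}$ and $\varepsilon_k=P_k^{-4}$. Let $L_0=1$ and $L_k=b_kL_{k-1}$. For $0\le k\le d$, divide the first $L_d$ coordinates into consecutive \textbf{$k$-intervals} of length $L_k$. There are $b_{k+1}\cdots b_d\le P_k$ of these. In particular, $L_d\le P_0\le P^{\tau_d}\le n$.

We shall describe a randomized procedure that works from left to right. For each $k$-interval with $k<d$, it finds a line that is supported on the interval and contains the corresponding part of a given point $a$. This line will nearly preserve all of the dual functions of order $k$ that have arisen so far. Every line is given a \textbf{base point} by a fixed rule.

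A \textbf{test} of order $k$ is a pair $(f,p)$ consisting of a signal and a position. Its \textbf{value} at $a$ is $D_kf(a_{>p})$. We begin by opening the tests $(f_1,0),\dots,(f_P,0)$ of order $d$. Whenever a test of order $j<d$ is opened, we draw $\alpha$ uniformly from $[0,1)$ and read a \textbf{guess}, which is an integer $g$ with $-P_j-1\le g\le P_j$. The guess is \textbf{true} at $a$ if the value of the test at $a$ lies in
\[\big[(g+\alpha)/P_j,\ (g+1+\alpha)/P_j\big).\]
Exactly one guess is true at $a$. However, the input to the procedure is a point $a$ together with an arbitrary list of guesses.

The line of a $0$-interval is its coordinate axis. For $k\ge1$, a $k$-interval $I$ is processed as follows. The whole procedure consists of processing the unique $d$-interval.

\begin{enumerate}[label=(\arabic*)]
\item For each test $(f,p)$ of order $k$ opened so far, let $\lambda$ be the sum of the base points of the lines of the $k$-intervals lying after $p$ and before $I$. Call the translate $z\mapsto f(\lambda+z)$ a \textbf{current signal}; we always use its order-$k$ feature map. For each current signal, draw a new uniformly random tuple $Y$ of $b_k^{15}$ elements of $V$.
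\item Process the $(k-1)$-intervals in $I$ in order, obtaining lines $\ell_1,\dots,\ell_{b_k}$ with base points $o_1,\dots,o_{b_k}$. Immediately after obtaining $\ell_i$, open tests of order $k-1$, at the last position of its interval, for the functions
\[z\mapsto C(o_1+\dots+o_{i-1}+h+y+z,\ o_1+\dots+o_{i-1}+h'+y'+z).\]
Here $C$ is the kernel of a current signal, $h,h'\in\ell_i$, and $y$ and $y'$ run through the entries of the tuple $Y$ for that signal and the elements of $Y_0$. By (\ref{lower}), these are dual functions of order $k-1$. The moment at which this step ends is the \textbf{stage} of $I$. Let $B=\ell_1+\dots+\ell_{b_k}$.
\item If $k=d$, stop. Otherwise choose, by a fixed rule, a largest family of disjoint admissible lines in $B$, as defined below. If one of these contains the part of $a$ in $I$, it is the line of $I$. If none does, the run \textbf{fails}.
\end{enumerate}

At the stage of $I$, let $\Gamma_0$ be the sum of those lines found so far that have not yet been used to form a line of a longer interval. Thus $B$ is a summand of $\Gamma_0$. A \textbf{cell} is a set $\Gamma_0+z$ where $z$ is supported after $I$. A cell is \textbf{$j$-correct} if all guesses read so far for tests of order less than $j$ are true at all of its points. It is \textbf{clean} if, for every current signal, the tuple $Y$ is $\theta_k$-good at every point of $B+z$. A line $\ell$ in $B$ is \textbf{admissible} if, whenever $\Gamma_0+z$ is $k$-correct and clean, $\ell+z$ has $\delta$-diameter at most $P_k^{-6}$ for every current signal.

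The family in step (3) depends only on the earlier lines, random choices, and guesses. Hence, when the random choices and the guesses are fixed, the points whose runs reach a given stage are partitioned into cells, and all points of a cell have the same run up to that stage.

The schedule on which tests are opened does not depend on the run. If there are at most $P_k$ tests of order at least $k$, then there are at most $b_k^2\cdot b_k\cdot q^2(2b_k^{15})^2\le4b_k^{35}$ tests of order $k-1$. By downward induction, there are at most $P_k$ tests of order at least $k$ for every $k$. The guesses for these tests can be chosen in at most $(3P_k)^{P_k}\le\exp(P_k^2)$ ways.

We first compare two cells.

\begin{sublemma}
\label{compare}
At the stage of a $k$-interval, let $\Gamma_0+z$ and $\Gamma_0+z'$ be $k$-correct and clean. Let $j\ge1$ and $x,x'\in\ell_1+\dots+\ell_j$. Let $w$ and $w'$ lie in $\ell_{j+1}+\dots+\ell_{b_k}+z$ and $\ell_{j+1}+\dots+\ell_{b_k}+z'$, respectively. Then, for every current signal and all $y,y'$ in $Y_0$,
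\[|\ip{\rho(x+w+y)}{\rho(x'+w+y')}-\ip{\rho(x+w'+y)}{\rho(x'+w'+y')}|\le30b_k^{-2}.\]
\end{sublemma}

Form a path from $x$ to $o_1+\dots+o_j$ by replacing the components of $x$ by base points, from left to right. Follow it by the reverse of the corresponding path for $x'$. The translates of this path by $w$ and $w'$ lie in $B+z$ and $B+z'$, so $Y$ is good at all of their points. Each kernel value in the hypothesis of Lemma~\ref{path} is the value of a test from step (2) at a point of one of the two cells. Corresponding values on the two paths belong to the same test. Thus they differ by at most $1/P_{k-1}\le\theta_k^2$. As $10(2j+1)\theta_k\le30b_k^{-2}$, Lemma~\ref{path} gives \ref{compare}.

\begin{sublemma}
\label{pack}
Let $1\le k<d$. If some cell $\Gamma_0+z^*$ at the stage of a $k$-interval is $k$-correct and clean, then the family in step {\rm (3)} covers all but a $2^{-P_k^3}$ fraction of $B$.
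\end{sublemma}

Write $B=B_1+\dots+B_m$, where $m=P_k^3$ and each $B_i$ is a sum of $P_k^{7c_k}$ consecutive lines. Let $w_i$ be the sum of $z^*$ and the base points of all lines after $B_i$. For each $i$ and each $x_{<i}$ in $B_1+\dots+B_{i-1}$, apply Theorem~\ref{local}, with parameter $P_k^7$, to the current signals and the flat $x_{<i}+B_i+w_i$. Cutting the resulting flats into lines, we get disjoint lines $\ell$ that cover at least half of $B_i$, such that each $x_{<i}+\ell+w_i$ has diameter at most $P_k^{-7}$ for every current signal.

Given $x=x_1+\dots+x_m$ in $B$, take the least $i$ for which $x_i$ lies on one of the lines $\ell$ chosen for $x_{<i}=x_1+\dots+x_{i-1}$. Assign to $x$ the line $x_{<i}+\ell+x_{i+1}+\dots+x_m$. All points of this line are assigned the same line, and at most a $2^{-m}$ fraction of $B$ is assigned no line. By \ref{compare}, when $\Gamma_0+z$ is $k$-correct and clean, the translate by $z$ of an assigned line has squared diameter at most $P_k^{-14}+120b_k^{-2}\le P_k^{-12}$. Thus the assigned lines are admissible, and \ref{pack} holds.

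It remains to show that the run with true guesses usually succeeds. A \textbf{state} at a given stage is a pair $(a,\gamma)$, where $\gamma$ is a list of guesses for the tests opened by that stage and the run on $(a,\gamma)$ reaches the stage. The \textbf{weight} of a set of states is its expected size divided by $q^n$. If the guesses of order less than $k$ are true at $a$, then they are determined, one after another, by $a$, the random choices, and the other guesses. This gives the following.

\begin{sublemma}
\label{few}
Fix a stage, the random choices, and $a$. There are at most $\exp(P_k^2)$ states $(a,\gamma)$ in which all guesses of order less than $k$ are true at $a$.
\end{sublemma}

A state $(a,\gamma)$ is \textbf{$k$-central} if, for all $j<k$, the value at $a$ of each test of order $j$ lies in the guessed interval, at distance more than $(k-j)\varepsilon_j$ from its ends. A cell is \textbf{$k$-stable} if, for all $j<k$, the value of each test of order $j$ varies by at most $\varepsilon_j$ on it. Suppose that the cell of $(a,\gamma)$ is $k$-stable. If $(a,\gamma)$ is $k$-central, then the cell is $k$-correct. If $(a,\gamma)$ is $(k+1)$-central, then $(a',\gamma)$ is $k$-central for every $a'$ in the cell.

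\begin{sublemma}
\label{stable}
Let $1\le k\le d$.
\begin{enumerate}[label=(\alph*)]
\item At the stage of a $j$-interval with $j\ge k$, the $k$-central states whose cells are not $k$-stable have weight at most $\exp(-b_k^2)$.
\item At the stage of a $k$-interval, the $k$-central states whose cells are not both $k$-stable and clean have weight at most $2\exp(-b_k^2)$.
\end{enumerate}
\end{sublemma}

Tests of order zero are constant, so (a) holds for $k=1$. Next we show that (a) implies (b). Let the $k$-interval $I$ start after position $p$. Suppose that $(a,\gamma)$ is $k$-central and that its cell is $k$-stable but not clean. Then the cell has a point $a'$, differing from $a$ only in its component in $B$, such that a tuple drawn in step (1) is not good at $a'_{>p}$. All guesses of order less than $k$ are true at $a'$. Now fix $a'$ and the guesses of order at least $k$, and run the procedure with the other guesses true at $a'$. Each tuple is drawn after its signal has been determined. By Lemma~\ref{basic}(iii), the probability that one of them is not good at $a'_{>p}$ is at most $P_k\exp(-b_k^3/8)$. Each $(a',\gamma)$ arises from at most $q^{b_k}$ states $(a,\gamma)$. Hence these states have weight at most
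\[q^{b_k}\exp(P_k^2)\,P_k\exp(-b_k^3/8)\le\exp(-b_k^2),\]
and (b) follows.

Now let $k<d$, and assume (a) and (b) for $k$. Consider the stage of a $j$-interval with $j\ge k+1$, and a $(k+1)$-central state $(a,\gamma)$ whose cell $\Gamma_0+z$ is $k$-stable but not $(k+1)$-stable. Some test $(f,p)$ of order $k$ varies by more than $\varepsilon_k$ on this cell. Let $\lambda$ be the sum of the base points of the lines found for the $k$-intervals after $p$.

Let $a'$ be a point of the cell, and suppose that its cell at the stage of each earlier $k$-interval was $k$-correct and clean. Pass from $a'_{>p}$ to $\lambda+z$ by replacing the components in the $k$-intervals by base points, from left to right. By admissibility and (\ref{lip}), each replacement changes $D_kf$ by at most $P_k^{-6}$. Thus the value of the test at $a'$ is within $P_k^{-5}$ of $D_kf(\lambda+z)$. Since $2P_k^{-5}\le\varepsilon_k$, this cannot hold for all $a'$.

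Hence, for some $a'$ in the cell, $(a',\gamma)$ is $k$-central and extends a state counted in (b) at the stage of one of at most $P_k$ intervals. By \ref{few}, each such state has at most $\exp(P_k^2)$ extensions that are $k$-central. The cell $\Gamma_0+z$ lies in a translate of a sum of at most $P_k$ lines, so it has at most $q^{P_k}$ points. Adding the states whose cells are not $k$-stable, we get total weight at most
\[\exp(-b_k^2)+q^{P_k}\exp(P_k^2)\,P_k\cdot2\exp(-b_k^2)\le\exp(-b_k)\le\exp(-b_{k+1}^2).\]
This proves (a) for $k+1$, so \ref{stable} holds.

Finally, choose $a$ uniformly from $\Lambda$, and run the procedure with the guesses that are true at $a$. For each test, $\alpha$ is drawn after the value of the test has been determined. Thus a test of order $j$ has its value within $(d-j)\varepsilon_j$ of an end of its interval with probability at most $2(d-j)\varepsilon_jP_j\le2P_j^{-2}$. Apart from an event of probability at most $\sum_{j<d}2/P_j$, every state of the run is therefore $d$-central, and hence $k$-central for all $k\le d$.

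At the stage of a $k$-interval with $k<d$, the states whose cells are $k$-correct and clean have weight at most $\exp(P_k^2)$ by \ref{few}. By \ref{pack}, at most a $2^{-P_k^3}$ fraction of each such cell fails in step (3). Combining this with \ref{stable}(b), we see that the run ends in a cell that is $d$-correct and clean, except with probability at most
\[\sum_{j=0}^{d-1}\frac{2}{P_j}+\sum_{k=1}^{d-1}P_k\Big(2\exp(-b_k^2)+\exp(P_k^2)2^{-P_k^3}\Big)+2\exp(-P^2)\le\frac1P.\]
Fix random choices for which such final cells cover all but a $1/P$ fraction of $\Lambda$. These cells are disjoint, since a point of a $d$-correct cell determines all of the guesses. Each has the form $\ell_1+\dots+\ell_P+z$. Let $v_j$ be a direction vector of $\ell_j$. Then (i) holds, and (ii) follows from \ref{compare} with $k=d$, where the current signals are $f_1,\dots,f_P$.
\end{proof}

\section{Direct sums of lines}
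\label{direct}

The conclusion of Proposition~\ref{split} is one-sided. By applying it a second time, in the reverse order, we obtain sums of lines in which no line has any effect on distances along the others.

\begin{lemma}
\label{sum}
Assume that Theorem~\ref{local} holds for all orders less than $k$. Under the hypotheses of that theorem, let $b=P^{78}$. Then all but a $1/(2P)$ fraction of $\Lambda$ can be partitioned into flats, each of which has an affine identification with $GF(q)^b$ such that, for all $i$,
\[|\delta_i^*(u,u')^2-\delta_i^*(u+h,u'+h)^2|\le P^{-14}\]
whenever $u-u'$ and $h$ have disjoint supports.
\end{lemma}

\begin{proof}
Let $\theta=b^{-3}$ and $Q=b^{16}$. By Lemma~\ref{basic}(iii), there is a tuple $Y$ of length $b^{15}$ that is $\theta$-good for all of the feature maps $\rho_1,\dots,\rho_P$ at all but a $P\exp(-b^3/8)$ fraction of the points of $\Lambda$. Let $Y_0=Y\cup\{0\}$.

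As $Q^{\tau_k^2}\le P^{c_k}$, we can apply Proposition~\ref{split} to $\Lambda$ with $d=k$ and parameter $Q^{\tau_k}$, repeating signals as necessary. In each resulting flat, reverse the order of the basis given by that proposition, and apply the proposition again with parameter $Q$. Cut each flat so obtained into parallel flats whose direction space is spanned by its first $b$ basis vectors, say $v_1,\dots,v_b$. Discard those containing a point at which $Y$ is not good. The fraction of $\Lambda$ that is lost is at most $2/Q+q^bP\exp(-b^3/8)\le1/(2P)$.

Identify a remaining flat with $GF(q)^b$ using $v_1,\dots,v_b$. Let $p$ and $p'$ be points of it that agree outside coordinate $j$, and let $y,y'\in Y_0$. Consider $\ip{\rho_i(p+y)}{\rho_i(p'+y')}$. By the second application of the proposition, this changes by at most $1/Q$ when $p$ and $p'$ are translated by a vector in ${\rm span}(v_{j+1},\dots,v_b)$. In the basis given by the first application, the supports of $v_1,\dots,v_{j-1}$ lie after the support of $v_j$. Hence the same bound holds for a translation in ${\rm span}(v_1,\dots,v_{j-1})$. Thus every translation whose $j$th coordinate is zero changes the inner product by at most $2/Q\le\theta^2$.

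We may assume that $u\neq u'$. Join $u$ to $u'$ by a path that changes the coordinates in the support of $u-u'$ one at a time. Apply Lemma~\ref{path}, for the feature map $\rho_i$, to this path and its translate by $h$. As $40(b+1)\theta\le P^{-14}$, the lemma follows.
\end{proof}

A \textbf{sunflower} is a family of distinct sets whose pairwise intersections all equal one set, the \textbf{core}. Its \textbf{petals} are obtained by deleting the core from its members. Erd\H{o}s and Rado \cite{er} proved that every family of more than $w!(q-1)^w$ sets of size $w$ contains a sunflower with $q$ members. We use this to find lines in a direct sum. For a set $S$ of coordinates, $\mathbf{1}_S$ denotes its characteristic vector.

\begin{lemma}
\label{sunflower}
Let $P$ be large, let $b=P^{78}$, and let $\Delta$ be a pseudometric on $GF(q)^b$. Suppose that
\begin{enumerate}[label=(\roman*)]
\item $|\Delta(u,u')^2-\Delta(u+h,u'+h)^2|\le P^{-14}$ whenever $u-u'$ and $h$ have disjoint supports; and
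\item $GF(q)^b$ has a partition into at most $2^{P^{16}}$ classes of diameter at most $P^{-7}$.
\end{enumerate}
Then all but a $1/(2P)$ fraction of $GF(q)^b$ can be partitioned into $P$-dimensional flats of diameter at most $4P^{-5}$.
\end{lemma}

\begin{proof}
We begin by finding short lines in any sufficiently large set of coordinates.

\begin{sublemma}
\label{rotate}
Every set $J$ of $P^{36}$ coordinates contains disjoint non-empty sets $S_c$, for $c$ in $GF(q)$, with the following property. If $S$ is their union, and $x$ equals $c$ throughout $S_c$ for each $c$, then the line $\{x+\alpha\mathbf{1}_S:\alpha\in GF(q)\}$ has diameter at most $4qP^{-7}$.
\end{sublemma}

Let $w=P^{17}$. Label each $w$-element subset $T$ of $J$ by the list of the classes that contain the vectors $\alpha\mathbf{1}_T$, for $\alpha$ in $GF(q)$. There are at most $2^w$ labels, and there are at least $(P^{19})^w>2^ww!(q-1)^w$ subsets. Hence some sunflower with $q$ members has all of its labels equal. Let its core be $S_*$ and index its petals as $S_c$ for $c$ in $GF(q)$. The petals are non-empty because the members have equal size.

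For $c\neq c'$, the vectors $\alpha\mathbf{1}_{S_*\cup S_c}$ and $\alpha\mathbf{1}_{S_*\cup S_{c'}}$ are at distance at most $P^{-7}$. Now take any vector that equals $\alpha$ on $S_c$ and $0$ on $S_{c'}$. By (i), interchanging these two values moves the vector a distance of at most $2P^{-7}$. Each point of the line in \ref{rotate} assigns the $q$ elements of $GF(q)$ bijectively to the petals, and these points agree elsewhere. One bijection can be changed into any other by at most $2q$ interchanges involving $0$, since two such interchanges put a given non-zero element into place without disturbing those already placed. Thus \ref{rotate} holds.

Divide the coordinates into $P^5$ groups of size $P^{73}$. Fix a group, and let $X$ be the space of vectors supported on it. Call a line in $X$ \textbf{short} if all of its translates by vectors supported outside the group have diameter at most $4qP^{-7}$. Let $U$ be the union of a maximal family of disjoint short lines in $X$.

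\begin{sublemma}
\label{fraction}
$|U|\ge|X|/(3q^2)$.
\end{sublemma}

For each set $J$ of $P^{36}$ coordinates in the group, fix sets as in \ref{rotate}, and let $S(J)$ be their union. Let $E_J$ be the union of the lines in $X$ that are described there. It has density $\mu_J=q^{1-|S(J)|}$ in $X$. These lines are disjoint and short, so each of them meets $U$. Therefore $|U\cap E_J|\ge|E_J|/q$.

Let $W=\E_J\mu_J^{-1}1_{E_J}$. Then $\E_{x\in X}1_U(x)W(x)\ge1/q$. The set $E_J\cap E_{J'}$ is the union of at most $q^2$ sets, each defined by fixing the coordinates in $S(J)\cup S(J')$. Thus its density is at most $\mu_J\mu_{J'}q^{|J\cap J'|}$. A given set of $i$ coordinates lies in $J'$ with probability at most $P^{-37i}$, so
\[\E_{x\in X}W(x)^2\le\E_{J,J'}q^{|J\cap J'|}\le\big(1+(q-1)P^{-37}\big)^{P^{36}}<3.\]
The Cauchy--Schwarz inequality now gives \ref{fraction}.

For each group, partition $X$ into the chosen short lines and single points. The product of these partitions divides $GF(q)^b$ into flats. The dimension of the flat containing a random point is a sum of $P^5$ independent indicator variables, and its mean is at least $P^3/3$ by \ref{fraction}. By Chebyshev's inequality, this dimension is less than $P$ with probability at most $12/P^3\le1/(2P)$. Cut each flat of dimension at least $P$ into $P$-dimensional flats by fixing the components in all but $P$ of its lines. Each of these has diameter at most $P\cdot4qP^{-7}\le4P^{-5}$.
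\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
We argue by induction on $k$; no induction assumption is needed when $k=1$. Take the flats given by Lemma~\ref{sum}, and let $\Delta=\max_i\delta_i^*$. On each of these flats, $\Delta$ satisfies (i) of Lemma~\ref{sunflower}. It also satisfies (ii), by the first two parts of Lemma~\ref{basic}, because $(9P^7)^{16P^{15}}\le2^{P^{16}}$. Hence all but a $1/P$ fraction of $\Lambda$ can be partitioned into $P$-dimensional flats of $\Delta$-diameter at most $4P^{-5}$. By Lemma~\ref{basic}(i), each has $\delta_i$-diameter at most $(16P^{-5})^{1/3}\le1/P$ for all $i$.
\end{proof}

\section{Monochromatic flats}
\label{mono}

In this section, we prove Theorem~\ref{dichotomy}, Corollary~\ref{twocolors}, and Theorem~\ref{main}. The next lemma is the only place where Theorem~\ref{local} is applied. We use it for cosets as well as for subspaces, defining Gowers norms on a coset by translation.

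\begin{lemma}
\label{model}
Let $d\ge1$, let $P$ be large, and let $\dim V\ge P^{c_d}$. Let $0\le\beta\le\beta'\le1$, and suppose that a subset $A$ of $V$ has density between $\beta$ and $\beta'$ in every $P$-dimensional flat. Then there is a function $g\colon V\to[\beta,\beta']$ such that
\[\|1_A-g\|_{U^{d+1}}^{2^{d+1}}\le2/P.\]
\end{lemma}

\begin{proof}
Choose $g\colon V\to[\beta,\beta']$ to minimize the left-hand side, and let $D=D_d(1_A-g)$. For any $g'\colon V\to[\beta,\beta']$, the derivative of the left-hand side at $g$ in the direction $g'-g$ is $-2^{d+1}\E(g'-g)D$. This is non-negative, so
\[\|1_A-g\|_{U^{d+1}}^{2^{d+1}}=\E(1_A-g)D\le\E(1_A-g')D.\]
By Theorem~\ref{local} and (\ref{lip}), all but a $1/P$ fraction of $V$ can be partitioned into $P$-dimensional flats on each of which $D$ varies by at most $1/P$. On each of these flats, let $g'$ equal the density of $A$ in the flat; elsewhere, let $g'=\beta$. The flats contribute at most $1/P$ to $\E(1_A-g')D$, and so do the remaining points.
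\end{proof}

A \textbf{chain} is a sequence $\Lambda_1,\dots,\Lambda_k$ of flats avoiding $0$ in which each $\Lambda_{i+1}$ lies in the direction space $W_i$ of $\Lambda_i$. Every subsequence of a chain is a chain. Suppose that $y_i$ is chosen uniformly and independently from $\Lambda_i$ for each $i$. Then $y_1,\dots,y_k$ are linearly independent. Moreover, if the first non-zero entry of a vector $\pi$ in $\Pi_k$ is in position $i$, then $\pi\cdot y$ is uniformly distributed on $\Lambda_i$.

\begin{proof}[Proof of Theorem~\ref{dichotomy}]
Let $d=(q-1)(s-1)$, let $N=|\Pi_s|$, and let $\beta=q^{-t-1}$. Let $P$ be the least large integer for which $\zeta=(2/P)^{1/2^{d+1}}$ satisfies $N\zeta<\beta^N$. For $0\le i\le t$, put $Q_i=P^{(2c_d)^{t-i}}$. As $\log_2P\le2^{O(qs)}t$, it follows by (\ref{ck}) that $n\ge Q_0$ when $C$ is big enough.

Assume that (ii) fails. Starting from $W_0=GF(q)^n$, we construct a chain $\Lambda_1,\dots,\Lambda_t$ such that $\dim\Lambda_i=Q_i-1$ and some color has density less than $q^{-t}$ in $\Lambda_i$. Suppose that $W_{i-1}$ has been found. Its dimension is at least $Q_{i-1}-1\ge Q_i^{c_d}$.

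Assume that both colors have density at least $\beta$ in every $Q_i$-dimensional flat of $W_{i-1}$. By Lemma~\ref{model}, the indicator function of each color is within $\zeta$, in the $U^{d+1}$ norm on $W_{i-1}$, of a function with values in $[\beta,1]$. Take any green-red coloring of $\Pi_s$. By Lemma~\ref{count}, for a random $x$ in $W_{i-1}^s$, the probability that every $\pi\cdot x$ has the color of $\pi$ is at least $\beta^N-N\zeta>0$. For such an $x$, no $\pi\cdot x$ is zero, so the entries of $x$ span a projective flat of rank $s$ with the given coloring. Thus (ii) holds, a contradiction.

Hence some color has density less than $\beta$ in a $Q_i$-dimensional flat of $W_{i-1}$. Cut this flat into $q$ parallel hyperplanes, and let $\Lambda_i$ be one that avoids $0$. The same color has density less than $q\beta=q^{-t}$ in $\Lambda_i$. This completes the construction.

Choose $y_i$ at random from $\Lambda_i$ for each $i$. As $|\Pi_t|<q^t$, with positive probability no $\pi\cdot y$ has the sparse color of the flat $\Lambda_i$ that contains it. Fix such a choice. Let $F_i$ be the projective flat spanned by $y_i,\dots,y_t$, and let $F_{t+1}=\emptyset$. Then each $F_i-F_{i+1}$ is monochromatic. Thus one color class of $F_i$ is a color class of $F_{i+1}$, and the other is its complement in $F_i$. By downward induction, both color classes of each $F_i$ are comatroids. As $F_1$ has rank $t$, we conclude that (i) holds.
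\end{proof}

\begin{proof}[Proof of Corollary~\ref{twocolors}]
Apply Theorem~\ref{dichotomy} with $s+t-1$ in place of $t$, noting that $s+t-1\le2t$. If (ii) holds, there is a green projective flat of rank $s$. If (i) holds, then, by Lemma~\ref{perfect}, there are green and red projective flats whose ranks sum to $s+t-1$. Hence the first has rank at least $s$, or the second has rank at least $t$.
\end{proof}

When there are more than two colors, a flat in which one color is sparse need not be nearly monochromatic. We therefore use a chain in which the densest color of each flat cannot be made much denser.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $d=(q-1)(t-1)$, let $N=|\Pi_t|$, and let $k=r(t-1)+1$. Put $\eta=1/(8rN)$ and $m=(8rN+1)^k$. Let $P$ be the least large integer that is at least $k$ and for which $\zeta=(2/P)^{1/2^{d+1}}$ satisfies
\begin{equation}
\label{zeta}
N\zeta<\tfrac12(2r)^{-N}.
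\end{equation}
Then $\zeta\le\eta$. For $0\le j\le m$, put $Q_j=P^{(2c_d)^{m-j}}$. By (\ref{ck}),
\[\log_2\log_2Q_0\le12\cdot3^dm+\log_2\log_2P\le2^{O(qr^2t^2)}.\]
It therefore suffices to find a monochromatic projective flat of rank $t$ in an $r$-coloring of $PG(n-1,q)$ with $n\ge Q_0$.

For a flat $\Lambda$ avoiding $0$, let $\alpha(\Lambda)$ be the largest density of a color in $\Lambda$, so $\alpha(\Lambda)\ge1/r$. By repeatedly taking hyperplanes that avoid $0$, we get a chain $\Lambda_1,\dots,\Lambda_k$ with $\dim\Lambda_k\ge Q_0-k$. We now improve this chain. Suppose that, after $j$ improvements, $\dim\Lambda_k\ge Q_j-k$, and some $\Lambda_i$ contains a flat $\Lambda'$ of dimension $Q_{j+1}$ with $\alpha(\Lambda')>\alpha(\Lambda_i)+\eta$. Replace $\Lambda_i$ by $\Lambda'$, and rebuild the later flats by taking successive hyperplanes in the direction space of $\Lambda'$. Then $\dim\Lambda_k\ge Q_{j+1}-k$, and the sequence
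\[\big(\lfloor\alpha(\Lambda_1)/\eta\rfloor,\dots,\lfloor\alpha(\Lambda_k)/\eta\rfloor\big)\]
increases lexicographically. There are at most $m$ such sequences, so the process stops after $j$ improvements for some $j<m$. Let $Q=Q_{j+1}$, and let $W$ be the direction space of the final $\Lambda_k$. Then $\dim W\ge Q^{2c_d}-k\ge Q^{c_d}$. Moreover, no color has density exceeding $\alpha(\Lambda_i)+\eta$ in a $Q$-dimensional flat of $\Lambda_i$.

By the choice of $k$, some color class $A$ is a densest one in $t$ members of the chain. Relabel these, in order, as $\Lambda_1,\dots,\Lambda_t$, and let $\alpha_i=\alpha(\Lambda_i)$. These flats are disjoint, and each is a union of cosets of $W$. Apply Lemma~\ref{model}, with parameter $Q$, to each such coset. We obtain a function $g\colon\Lambda_1\cup\dots\cup\Lambda_t\to[0,1]$ such that $g\le\alpha_i+\eta$ on $\Lambda_i$, and $\|1_A-g\|_{U^{d+1}}\le\zeta$ on each coset.

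The mean of $g$ on $\Lambda_i$ is at least $\alpha_i-\zeta$. Hence the non-negative function $\alpha_i+\eta-g$ has mean at most $2\eta$ on $\Lambda_i$. By Markov's inequality, $g<\alpha_i/2$ on at most a $4r\eta=1/(2N)$ fraction of $\Lambda_i$. Now choose $y_i$ at random from $\Lambda_i$ for each $i$. With probability at least $\frac12$, all $N$ of the values $g(\pi\cdot y)$ are at least $1/(2r)$. Thus
\[\E_y\prod_{\pi\in\Pi_t}g(\pi\cdot y)\ge\tfrac12(2r)^{-N}.\]
Condition on the cosets of $W$ that contain $y_1,\dots,y_t$, and apply Lemma~\ref{count} in $W$. Replacing $g$ by $1_A$ changes each conditional expectation by at most $N\zeta$. By (\ref{zeta}), it follows that, for some $y$, every $\pi\cdot y$ lies in $A$. Then $y_1,\dots,y_t$ span a monochromatic projective flat of rank $t$, and the theorem is proved.
\end{proof}

\end{document}
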